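\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\def\C{\mathbb C}
\def\D{\mathbb D}
\def\cbar{\overline{\C}}
\def\CC{\mathcal C}
\def\DD{\mathcal D}
\def\KK{\mathcal K}
\def\LL{\mathcal L}
\def\MM{\mathcal M}
\def\NN{\mathcal N}
\def\RR{\mathcal R}
\def\YY{\mathcal Y}
\def\la{\lambda}
\def\La{\Lambda}
\def\bn{\mathbf n}
\def\smm{\smallsetminus}
\DeclareMathOperator{\Rat}{Rat}
\DeclareMathOperator{\Teich}{Teich}
\DeclareMathOperator{\re}{Re}

\begin{document}

\begin{center}{\Large\bf The connectedness locus of rational maps}\\[0.2cm]
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Douady and Hubbard proved that the quadratic polynomials with connected Julia set form a connected set, and the same is known for polynomials of every degree.

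We take up this question for rational maps of arbitrary degree $d\ge2$. We prove that a single component of the connectedness locus contains all of its geometrically finite maps, and in particular all postcritically finite maps. We also prove, with no assumption on the critical orbits, that the closed form of the locus, defined by the connectivity of the filled Julia set, is connected.

Both proofs pass through a network of algebraic curves, made of maps with $2d-3$ Cremer cycles, which lie entirely in the connectedness locus.
\end{abstract}

Subject class [2020]: Primary 37F46; Secondary 37F10, 37F31.

\section{Introduction}

The connectivity of the Mandelbrot set (\cite{DH}) is one of the basic facts about parameter spaces in complex dynamics. It was extended to cubic polynomials by Branner and Hubbard (\cite{BH}) and to polynomials of all degrees by Lavaurs (\cite{La}); see also DeMarco and Pilgrim (\cite{DP}). These proofs use the escape rate of the critical points, which organizes the complement of the connectedness locus, and the compactness of the locus itself.

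Neither tool is available for rational maps. There is no preferred basin. A Julia set may be disconnected because of an attracting cycle of any period, a parabolic cycle, a Siegel disc or a Herman ring. The connectedness locus is unbounded, and in general it is not closed. Its complement has been described for quadratic rational maps by Rees and Milnor (\cite{Re,Mi2}), and for maps with two critical points by Milnor (\cite{Mi3}). There a disconnected Julia set is always a Cantor set. In the full space of maps of degree $d\ge3$ there is no such dichotomy. To our knowledge it was not even known whether two postcritically finite maps of the same degree must lie in the same component of the locus.

In this paper we make no attempt to describe the complement. We build large connected subsets inside the locus, and we drive other maps into them by varying multipliers.

\medskip
{\noindent\bf Statements}

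Fix $d\ge2$ and set $m=2d-2$. Let $\MM$ be the space of M\"obius conjugacy classes of rational maps of degree $d$. It is an irreducible affine variety of dimension $m$ (\cite{Si}). We use the same letter for a map and its class. Superattracting cycles count as attracting.

Denote by $J(f)$ the Julia set of $f$, and by $K(f)$ its {\em filled Julia set}, that is, the set of points not attracted to any attracting cycle. Put
$$\CC=\{f\in\MM\mid J(f)\text{ is connected}\},\qquad
\KK=\{f\in\MM\mid K(f)\text{ is connected}\}.$$
We call $\CC$ the {\bf connectedness locus} and $\KK$ the {\bf closed connectedness locus}. On polynomials both conditions define the classical locus. In general $\CC\subset\KK$, the set $\KK$ is closed, and every map in $\KK\smm\CC$ has an indifferent cycle or a Herman ring. An example of such a map is $z-1/z+1$.

A map is {\em geometrically finite} if every critical point in its Julia set has a finite orbit.

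\begin{theorem}\label{main}
In every degree $d\ge2$, all geometrically finite maps with connected Julia set lie in one connected component of $\CC$. In particular this component contains every postcritically finite map and every hyperbolic map with connected Julia set.
\end{theorem}

\begin{theorem}\label{closed}
In every degree $d\ge2$, the closed connectedness locus $\KK$ is connected.
\end{theorem}

The projection $\Rat_d\to\MM$ is open and has connected fibers, so both theorems hold in $\Rat_d$ as well.

Let $\DD$ be the set of maps with $m$ distinct attracting cycles, the hyperbolic maps {\em of disjoint type}. Let $\NN$ be the set of maps with no attracting cycle. The two theorems are deduced from the following one.

\begin{theorem}\label{core}
Any two maps in $\DD$ are joined by a path in $\CC$.
\end{theorem}

The proofs are made of the following steps.
\begin{enumerate}
\item Every non-empty open and closed subset of $\KK$ meets $\NN$ (Prop.~\ref{push}).
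\item It then meets $\DD$ (Prop.~\ref{peak}).
\item A map with $m-1$ Cremer cycles belongs to $\CC$ (Prop.~\ref{cremer}).
\item Every postcritically finite map is connected to $\DD$ within $\CC$ (Prop.~\ref{pcf}).
\item The curves of maps given by Step 3 link all components of $\DD$ (Theorem~\ref{core}).
\end{enumerate}
Steps 1 and 2 use the reciprocals of the multipliers as substitutes for compactness. Steps 3 and 4 combine quasi-conformal deformation with rigidity. Step 5 is a monodromy argument.

\medskip
{\noindent\bf Remarks.}
We do not prove that $\CC$ itself is connected. By Theorem~\ref{main}, this would follow from the density of geometrically finite maps in $\CC$. By Theorem~\ref{closed}, $\CC$ does become connected after adding certain maps with an indifferent cycle or a Herman ring.

Several ideas are borrowed. The use of bounded reciprocal multipliers goes back to McMullen's rigidity theorem (\cite{Mc1}). Step 2 is modeled on the description, by Dujardin and Favre (\cite{DF}), of the Shilov boundary of the polynomial connectedness locus. Step 5 relies on theorems of Gorbovickis (\cite{G1,G2}) on maps with marked cycles.

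\medskip
{\noindent\bf Organization.}
Steps 1 and 2 occupy \S\ref{reduce} and \S\ref{maximum}, where we deduce Theorem~\ref{closed} from Theorem~\ref{core}. In \S\ref{count} we prove a rigidity lemma and carry out Step 3. In \S\ref{finite} we carry out Step 4 and deduce Theorem~\ref{main} from Theorem~\ref{core}. The proof of Theorem~\ref{core} is in \S\ref{network}. Two lemmas of a standard nature are placed in the appendices.

\section{Reducing to maps without attracting cycles}\label{reduce}

\subsection{The two loci}

A non-empty compact subset of $\cbar$ is connected if and only if all its complementary components are simply connected. Thus $f\in\CC$ when all Fatou components of $f$ are simply connected, and $f\in\KK$ when all components of its attracting basins are. In particular $\CC\cup\NN\subset\KK$.

\begin{lemma}\label{Kclosed}
The set $\KK$ is closed in $\MM$.
\end{lemma}

\begin{proof}
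If $f\notin\KK$, some attracting basin of $f$ contains a Jordan curve with Julia points on both sides, hence with repelling periodic points on both sides. For nearby maps the curve still lies in an attracting basin and still separates two repelling periodic points.
\end{proof}

\begin{lemma}\label{one}
Suppose that the full basin of a cycle of attracting, parabolic or Siegel domains contains at most one critical point, counted with multiplicity. Then all its components are simply connected. In particular $\DD\subset\CC$.
\end{lemma}

\begin{proof}
Let $\Delta$ be a small trapping disc, an attracting petal or a Siegel disc, respectively. By the Riemann--Hurwitz formula, a domain that maps properly onto a disc with at most one critical point is a disc. By induction all components of $f^{-n}(\Delta)$ are discs. Each component of the basin is an increasing union of such discs.

If $f\in\DD$, each of its $m$ basins contains exactly one critical point, and there is no other Fatou component.
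\end{proof}

\subsection{Two deformations}\label{deformations}

{\noindent\bf Shifting a superattracting cycle.}
Let $O$ be a superattracting cycle of $f$, of period $p$. Take a local coordinate centered at a point of $O$, and small round discs $D'\subset\subset D$ around $0$ with the following properties:
\begin{itemize}
\item $f^p(\overline D)\subset D'$, and $f^j(\overline D)\cap\overline D=\emptyset$ for $0<j<p$;
\item $0$ is the only critical point of $f^p$ in $\overline D$.
\end{itemize}
Let $\rho$ be a smooth function supported in $D$ and equal to $1$ on $D'$. For small $t\ge0$ put
$$\eta_t(z)=z+t\rho(z),\qquad G_t=\eta_t\circ f,$$
where $\eta_t$ is the identity outside $D$.

The return map of $G_t$ to $D$ is $f^p+t$. The map $G_t$ is holomorphic outside $f^{-1}(D\smm D')$, and each $G_t$-orbit meets this set at most once. By Shishikura's principle (\cite{Sh}), $G_t$ preserves a bounded Beltrami form, which is supported in the basin of $O$ and vanishes on $D$. This form depends continuously on $t$. Integrating it gives a path of rational maps $f_t=\varphi_tG_t\varphi_t^{-1}$ with $f_0=f$.

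The map $f^p+t$ sends $D$ compactly into itself, so it has a fixed point that attracts $D$. For $t>0$ this fixed point is not critical, since $0$ is not fixed. Outside the basin of $O$ we have $G_t=f$. We have shown:

\begin{lemma}\label{shift}
For small $t>0$, the cycle $O$ continues as an attracting cycle of $f_t$ with non-zero multiplier. The other attracting cycles keep their multipliers, and there are no new ones. Moreover $J(f_t)=\varphi_t(J(f))$ and $K(f_t)=\varphi_t(K(f))$.
\end{lemma}

{\noindent\bf Varying a multiplier.}
Now let $O$ be an attracting cycle with multiplier $e^{\tau_0}\ne0$, and let $w$ be a linearizing coordinate. For $\re\tau<0$ put $\alpha=(\tau-\tau_0)/\re\tau_0$. Then $\re\alpha>-1$, so $w\mapsto w|w|^\alpha$ is quasi-conformal. Spreading its Beltrami form over the basin of $O$ gives the following well-known family (see \cite{MS}).

\begin{lemma}\label{vary}
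There is a holomorphic family $g_\tau$, $\re\tau<0$, of rational maps quasi-conformally conjugate to $g_{\tau_0}=f$, in which $O$ has multiplier $e^\tau$. The other attracting multipliers are constant.
\end{lemma}

\subsection{Multipliers as coordinates}\label{coordinates}

Denote by $\LL\subset\MM$ the locus of flexible Latt\`es maps.

\begin{theorem}[McMullen \cite{Mc1}]\label{mcm}
{\rm(a)} Consider an algebraic family of rational maps over an irreducible quasi-projective variety. If the periods of its attracting cycles are bounded, then its image in $\MM$ is a point or lies in $\LL$.

{\rm(b)} There is $n_0\ge2$ such that each $f\in\MM\smm\LL$ is isolated among the maps $g$ for which $g^n$ and $f^n$ have the same fixed point multipliers for all $n\le n_0$.
\end{theorem}

Let $\MM^\circ$ be the set of maps with no superattracting cycle of period at most $n_0$. It is the complement of the zero set of a regular function, so it is affine. Fix generators $u_1,\dots,u_s$ of its ring of regular functions. They embed $\MM^\circ$ as a closed subset of $\C^s$.

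For each $n\le n_0$, take the elementary symmetric functions of the {\em reciprocals} of the $d^n+1$ fixed point multipliers of $f^n$. These are regular functions on $\MM^\circ$. Let $R$ be the $\C$-algebra that they generate.

\begin{lemma}\label{zmt}
For each $f\in\MM^\circ\smm\LL$ there are a regular function $h$ on $\MM^\circ$ and an integer $e$ such that $h(f)\ne0$ and $h,\,h^eu_1,\dots,h^eu_s$ are integral over $R$.
\end{lemma}

\begin{proof}
By Theorem~\ref{mcm}(b), the ring $S$ of regular functions on $\MM^\circ$ is quasi-finite over $R$ at $f$. Let $S'$ be the integral closure of $R$ in $S$. Zariski's main theorem (\cite[Tag 00Q9]{St}) gives $h\in S'$ with $h(f)\ne0$ and $S'[1/h]=S[1/h]$.
\end{proof}

\subsection{Removing the attracting cycles}

\begin{proposition}\label{push}
Every non-empty open and closed subset $\KK_1$ of $\KK$ meets $\NN$.
\end{proposition}

\begin{proof}
Choose $f\in\KK_1$ with the least number $k$ of attracting cycles, and suppose $k\ge1$. The deformations of \S\ref{deformations} stay in $\KK$, hence in $\KK_1$. By Lemma~\ref{shift} we may assume that $f$ has no superattracting cycle. Then $f\in\MM^\circ\smm\LL$. Take $h$ from Lemma~\ref{zmt}, and take the family $g_\tau$ of Lemma~\ref{vary} for one attracting cycle $O$. This family lies in $\MM^\circ$.

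Along the family, the multiplier of each periodic point is a non-vanishing holomorphic function of $\tau$. Its modulus is either at most $1$ throughout or at least $1$ throughout. So its reciprocal belongs to the Nevanlinna class of the half-plane, and so does $r(g_\tau)$ for every $r\in R$.

A root of a monic polynomial with coefficients $b_j$ has modulus at most $1+\max|b_j|$. Hence $h(g_\tau)$ and the functions $h(g_\tau)^eu_j(g_\tau)$ belong to the Nevanlinna class too. Since $h(g_{\tau_0})\ne0$, every $u_j(g_\tau)$ has a finite non-tangential limit at almost every point of the imaginary axis.

At a point where all these limits exist, $g_\tau$ converges to some $g\in\MM^\circ$. By Lemma~\ref{Kclosed} the set $\KK_1$ is closed in $\MM$, so $g\in\KK_1$. The attracting cycles of $g$ continue to distinct attracting cycles of the nearby maps $g_\tau$. None of these is $O$, whose multiplier tends to the unit circle. So $g$ has fewer than $k$ attracting cycles, a contradiction.
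\end{proof}

\section{A maximum principle}\label{maximum}

\subsection{Reaching a map of disjoint type}

We need two known approximation results.

\begin{theorem}\label{approx}
Every postcritically finite map without superattracting cycles lies in the closure of $\DD$.
\end{theorem}

Indeed, such a map is a limit of maps with $m$ indifferent cycles, by Buff and Epstein (\cite{BE}), and by Buff and Gauthier (\cite{BG}) for flexible Latt\`es maps. By Shishikura (\cite{Sh}), all the indifferent cycles of a map can be made attracting by an arbitrarily small perturbation.

\begin{proposition}\label{peak}
Let $U\subset\MM$ be open, with $U\cap\NN\ne\emptyset$ and $\partial U\cap\NN=\emptyset$. Then $U\cap\DD\ne\emptyset$.
\end{proposition}

\begin{proof}
Take $f\in U\cap\NN$. If $f\in\LL$ we use Theorem~\ref{approx}. Otherwise take $h$ from Lemma~\ref{zmt}, and put $c=|h(f)|>0$.

\medskip
{\noindent\bf A compact set.}
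For $n\ge n_0$ put $r_n=1-1/n$. Let $\NN_n$ be the set of maps whose cycles of period at most $n$ all have multipliers of modulus at least $r_n$. The sets $\NN_n$ are closed in $\MM$, are contained in $\MM^\circ$, and decrease to $\NN$.

Each element of $R$ is bounded on $\NN_n$. Therefore $h$ and the $h^eu_j$ are bounded there. It follows that the $u_j$ are bounded on
$$Q_n=\{g\in\NN_n\cap\overline U\mid |h(g)|\ge c\},$$
so $Q_n$ is compact. These sets decrease, they contain $f$, and their intersection misses $\partial U$. Fix $n$ so large that $Q_n\subset U$.

\medskip
{\noindent\bf An extremal map.}
Among the points of $Q_n$ at which $|h|$ is maximal, choose a point $g$ that maximizes $\sum|u_j|^2$. Let $O_1,\dots,O_k$ be the cycles of $g$ of period at most $n$ whose multipliers have modulus exactly $r_n$. We claim that $k\ge m$. This gives $g\in U\cap\DD$.

Work in $\Rat_d$, which has dimension $m+3$. The cycles $O_i$ move holomorphically near $g$. For maps close to $g$, every other cycle of period at most $n$ has a multiplier of modulus greater than $r_n$. Otherwise such cycles would accumulate on an attracting cycle of $g$ and be its continuations, and that cycle would be one of the $O_i$.

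So the germ at $g$ of the analytic set on which the multipliers of $O_1,\dots,O_k$ are constant lies over $\NN_n\cap U$. If $k<m$, this germ has dimension at least $4$, whereas the conjugacy class of $g$ has dimension $3$. It then contains a holomorphic disc centered at $g$ whose projection to $\MM$ is not constant.

On this disc $|h|$ is maximal at the center, so $h$ is constant. Hence the disc consists of points of $Q_n$ at which $|h|$ is maximal. Then $\sum|u_j|^2$ is maximal at the center too, so all the $u_j$ are constant. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{closed} using Theorem \ref{core}}

Suppose that $\KK$ is the disjoint union of two non-empty closed sets $\KK_1$ and $\KK_2$. Choose an open set $U\supset\KK_1$ whose closure misses $\KK_2$. Then $\partial U$ misses $\KK$, and therefore misses $\NN$.

By Propositions~\ref{push} and \ref{peak}, $U$ meets $\DD$. As $\DD\subset\KK$, the set $\KK_1$ meets $\DD$. For the same reason $\KK_2$ meets $\DD$. This contradicts Theorem~\ref{core}, because $\CC\subset\KK$. \qed

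\section{Counting critical orbits}\label{count}

\subsection{Known inequalities}

Let $\delta(f)$ be the number of grand orbits that contain a critical point with infinite forward orbit. Let $\gamma(f)$ be the number of cycles with multiplier $0<|\la|\le1$.

\begin{theorem}\label{FS}
{\rm(a) (Shishikura \cite{Sh})} The number of non-repelling cycles plus twice the number of cycles of Herman rings is at most $m$.

{\rm(b) (Epstein \cite{Ep})} We have $\gamma(f)\le\delta(f)$. This remains true if each parabolic cycle is counted as many times as it has cycles of attracting petals.
\end{theorem}

\begin{theorem}[McMullen--Sullivan \cite{MS}]\label{MSdim}
The quasi-conformal conjugacy class of $f$ is the image of a connected complex manifold $\Teich(f)$ under a holomorphic map to $\MM$ with discrete fibers. Moreover
$$\dim\Teich(f)\ge n_{AC}+n_{HR}-n_P.$$
Here $n_{HR}$ and $n_P$ are the numbers of cycles of Herman rings and of parabolic domains. The number $n_{AC}$ counts the critical points of the Fatou set with infinite orbit, two of them being identified when their grand orbits have the same closure.
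\end{theorem}

In a parabolic basin, or in an attracting basin with non-zero multiplier, two points with infinite orbits are identified in this way only when they have the same grand orbit.

\subsection{A rigidity lemma}

{\noindent\bf Definition.} List the critical points $c_1,\dots,c_m$ with multiplicity. A {\em system of relations $\RR$ with $k$ free points} consists of $k$ distinguished indices and, for each remaining index $i$, one equation of one of two kinds:
$$f^a(c_i)=f^b(c_i)\ \text{ with }a\ne b,\qquad\text{or}\qquad f^a(c_i)=f^b(c_j)\ \text{ with $j$ distinguished}.$$
A map satisfying $\RR$ has $\delta(f)\le k$. Conversely every map $f$ satisfies some system with $\delta(f)$ free points.

\begin{lemma}\label{rigid}
Fix a system $\RR$ with $k\ge1$ free points, integers $p_1,\dots,p_k\ge1$, and numbers $\la_1,\dots,\la_k$ with $0<|\la_i|\le1$. Only finitely many $f\in\MM$ satisfy $\RR$ and have points $z_1,\dots,z_k$ in distinct cycles with
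$$f^{p_i}(z_i)=z_i,\qquad (f^{p_i})'(z_i)=\la_i.$$
\end{lemma}

\begin{proof}
These maps, with their markings, form a quasi-projective variety. By Theorem~\ref{FS}(b), each of them has $\gamma(f)=\delta(f)=k$. So the distinguished critical points have infinite orbits. An attracting cycle is therefore either one of the $k$ marked cycles, or contains a critical point subject to an equation of the first kind. In both cases its period is bounded.

Now apply Theorem~\ref{mcm}(a) to each irreducible component. Latt\`es maps do not occur, because all their cycles are repelling.
\end{proof}

\begin{corollary}\label{small}
Suppose $\gamma(f)=\delta(f)\ge1$. Then $\dim\Teich(f)$ is at most the number $l$ of attracting cycles of $f$ with non-zero multiplier.
\end{corollary}

\begin{proof}
On $\Teich(f)$ the critical relations persist and the indifferent multipliers are constant. The $l$ non-zero attracting multipliers define a holomorphic map $\Teich(f)\to\C^l$. By Lemma~\ref{rigid} and Theorem~\ref{MSdim}, its fibers are countable.
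\end{proof}

\subsection{Maps with many Cremer cycles}

Let $\mathbb S$ be the set of $\la$ on the unit circle that are not roots of unity and satisfy
$$\liminf_{q\to\infty}|\la^q-1|^{1/b^q}=0\quad\text{for every integer } b\ge2.$$
This is a dense $G_\delta$ subset of the circle. Every cycle of a rational map of degree $d$ with multiplier in $\mathbb S$ is a Cremer cycle (\cite[\S11]{Mi1}).

\begin{proposition}\label{cremer}
A map with at least $m-1$ Cremer cycles has a connected Julia set.
\end{proposition}

\begin{proof}
By Theorem~\ref{FS}(a), the map $f$ has no Herman ring and at most one further non-repelling cycle. So either $J(f)=\cbar$, or the Fatou set is the full basin of a single attracting, parabolic or Siegel cycle $O$. Consider the second case.

If $O$ is superattracting, then $\gamma(f)=m-1$ and one critical point is periodic. If it is not, then $\gamma(f)=m$. In both cases Theorem~\ref{FS}(b) gives $\gamma(f)=\delta(f)$. It also shows that all critical points are simple and that, apart from the periodic one, they have infinite orbits lying in distinct grand orbits. If $O$ is parabolic, it has only one cycle of petals.

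Let $\nu$ be the number of critical points of the Fatou set with infinite orbit. We compare Theorem~\ref{MSdim} with Corollary~\ref{small}.
\begin{itemize}
\item If $O$ is attracting with non-zero multiplier, then $\nu\le\dim\Teich(f)\le1$.
\item If $O$ is parabolic, then $\nu-1\le\dim\Teich(f)=0$.
\item If $O$ is superattracting or Siegel, then $n_{AC}=0$, so $\nu=0$.
\end{itemize}
In each case the Fatou set contains at most one critical point, and Lemma~\ref{one} applies.
\end{proof}

\section{Geometrically finite maps}\label{finite}

In this section we assume Theorem~\ref{core}, and we denote by $\CC_0$ the component of $\CC$ that contains $\DD$. It is closed in $\CC$. Recall that postcritically finite maps have connected Julia sets (\cite{Mi1}).

\subsection{Removing a superattracting cycle}

\begin{proposition}\label{pcf}
Every postcritically finite map belongs to $\CC_0$.
\end{proposition}

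\begin{proof}
We use induction on the number $k$ of superattracting cycles of the map $f$. For $k=0$ the result follows from Theorem~\ref{approx}. Suppose $k\ge1$, and let $O$ be a superattracting cycle, of period $p$.

\medskip
{\noindent\bf 1. Releasing one critical orbit.}
Apply Lemma~\ref{shift}, with $D$ so small that $\overline D\smm\{0\}$ misses the critical orbits. Let $c$ be a critical point in the basin of $O$, and let $j\ge1$ be the first time with $f^j(c)\in D$. Then $f^j(c)=0$, so $G_t^j(c)=t$.

Thus, for a small $t>0$, all critical orbits of $f_t$ in the basin of $O$ merge. The other critical orbits are still finite. So $f_t$ satisfies a system $\RR$ with one free point.

Apply Lemma~\ref{vary} to $f_t$ and $O$. The resulting maps $g_\tau$ satisfy $\RR$, have exactly $k$ attracting cycles, and are joined to $f$ by paths in $\CC$.

\medskip
{\noindent\bf 2. Moving to a Cremer multiplier.}
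Consider the algebraic set of tuples $(g,c_1,\dots,c_m,z)$ that satisfy $\RR$ and $g^p(z)=z$. On it put $\la=(g^p)'(z)$. The family $g_\tau$, with its markings, lies in one irreducible component $\YY$.

Let $\Gamma\subset\MM\times\C$ be the Zariski closure of the image of $\YY$ under $(g,\la)$. By Lemma~\ref{rigid}, this image has a finite fiber over each $\la$ with $0<|\la|<1$. Hence $\Gamma$ is a curve, and $\la$ is not constant on it. Outside a finite subset of $\C$, the function $\la:\Gamma\to\C$ is a finite covering, and its fibers lie in the image of $\YY$.

Choose $a\in\mathbb S$ outside this finite set. As $\tau$ tends horizontally to a logarithm of $a$, the point $(g_\tau,e^\tau)$ converges to a point $(g,a)$ in the image of $\YY$. The map $g$ satisfies $\RR$ and has a Cremer cycle. As at the end of the proof of Proposition~\ref{push}, it has at most $k-1$ attracting cycles.

\medskip
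{\noindent\bf 3. The limit lies in $\CC$.}
By Theorem~\ref{FS}(b), $\gamma(g)=\delta(g)=1$. So every non-repelling cycle of $g$ other than the Cremer cycle is superattracting. By Corollary~\ref{small}, $\Teich(g)$ is a point. By Theorem~\ref{MSdim}, $g$ has no Herman ring.

It follows that $J(g)=K(g)$, and this set is connected by Lemma~\ref{Kclosed}. Thus $f$ is joined to $g$ by a path in $\CC$.

\medskip
{\noindent\bf 4. The limit lies in $\CC_0$.}
Take a holomorphic disc in $\YY$, centered over $(g,a)$, on which $\la$ is not constant. Since $|a|=1$, this family is not $J$-stable at the center. So some marked critical point is active there, meaning that its iterates do not form a normal family of the parameter (\cite[Theorem 4.2]{Mc3}). In view of $\RR$, the distinguished critical point is active.

By Montel's theorem there are parameters $g_j\to g$ in the disc at which this point lands on a repelling cycle. The maps $g_j$ are postcritically finite.

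A superattracting cycle of $g_j$ must contain a critical point subject to an equation of the first kind, so its period is bounded independently of $j$. For large $j$ it is therefore the continuation of a superattracting cycle of $g$. Hence $g_j$ has at most $k-1$ superattracting cycles, and $g_j\in\CC_0$ by induction. Since $g\in\CC$, we get $g\in\CC_0$, and then $f\in\CC_0$.
\end{proof}

\subsection{Proof of Theorem \ref{main} using Theorem \ref{core}}

Let $f\in\CC$ be geometrically finite. If $f$ has no parabolic cycle, then Lemma~\ref{blaschke} joins it to a postcritically finite map by a path in $\CC$. So $f\in\CC_0$ by Proposition~\ref{pcf}.

In general we use a theorem of Cui and Tan (\cite{CT}): a geometrically finite map is a limit of geometrically finite maps that have no parabolic cycle and whose Julia sets are homeomorphic to its own. These maps lie in $\CC_0$, and so does $f$. \qed

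\section{Proof of Theorem \ref{core}}\label{network}

\subsection{Maps with marked cycles}

For a tuple $\bn=(n_1,\dots,n_k)$ of positive integers, let $X_\bn$ be the variety of all $(f,z_1,\dots,z_k)$ such that $f\in\Rat_d$, each $z_i$ has exact period $n_i$ and multiplier different from $1$, and the $z_i$ lie in distinct cycles. The projection $X_\bn\to\Rat_d$ is a local isomorphism, so $X_\bn$ is smooth. Let $\La_\bn:X_\bn\to\C^k$ record the multipliers.

We call $\bn$ {\em admissible} if $k=m$, $X_\bn\ne\emptyset$, and at most $d$ of its entries equal $1$. The periods of the attracting cycles of a map in $\DD$ form an admissible tuple, because a rational map always has a fixed point that is not attracting.

\begin{theorem}[Gorbovickis \cite{G1,G2}]\label{gor}
Each non-empty $X_\bn$ is irreducible. If $\bn$ is admissible, then $\La_\bn$ is dominant.
\end{theorem}

A dominant morphism of complex varieties is a locally trivial topological fibration over some non-empty Zariski open subset of the target (\cite[Corollaire 5.1]{Ve}). For each admissible $\bn$ we fix such a subset $W_\bn\subset\C^m$ for $\La_\bn$. Paths in $W_\bn$ can be lifted. The set $\La_\bn^{-1}(W_\bn)$ is irreducible, hence path connected, and it is dense in $X_\bn$.

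By Lemma~\ref{one} and Proposition~\ref{cremer}, we have the following.

\medskip
{\noindent\bf Basic principle.} A point $x\in X_\bn$ projects into $\CC$ if $\La_\bn(x)\in\D^m$, or if at least $m-1$ coordinates of $\La_\bn(x)$ belong to $\mathbb S$.

\subsection{Maps with the same periods}

\begin{lemma}\label{same}
Let $\bn$ be admissible. There is a path component $\CC(\bn)$ of $\CC$ that contains the projection of $\La_\bn^{-1}(\D^m)$, and the projection of $\La_\bn^{-1}(b)$ for every $b\in W_\bn\cap\mathbb S^m$.
\end{lemma}

\begin{proof}
We drop the index $\bn$. By Lemma~\ref{lines} there is $a\in W\cap\mathbb S^m$ such that $\pi_1(W,a)$ is generated by loops along each of which only one coordinate varies.

Let $x,y\in\La^{-1}(a)$. Join them by a path in $\La^{-1}(W)$. Its projection is homotopic in $W$ to a product of such loops. Lift this product starting from $x$. By homotopy lifting, the lift ends at a point that can be joined to $y$ inside $\La^{-1}(a)$. Along the lift and inside the fiber, at least $m-1$ multipliers belong to $\mathbb S$. So $\La^{-1}(a)$ projects into a single path component of $\CC$. We call it $\CC(\bn)$.

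The set $W\cap\D^m$ is connected, being the complement of a proper analytic subset of $\D^m$. Since $W$ is open, any point of $W\cap\D^m$ can be joined to any $b\in W\cap\mathbb S^m$ by a path that lies in $W\cap\D^m$ except for its endpoint. All lifts of such paths project into $\CC$.

Taking $b=a$ shows that $\La^{-1}(W\cap\D^m)$ projects into $\CC(\bn)$. Running the paths backwards gives the same conclusion for each $\La^{-1}(b)$. Finally, $\La^{-1}(\D^m)$ is a manifold in which $\La^{-1}(W\cap\D^m)$ is dense, so it also projects into $\CC(\bn)$.
\end{proof}

\subsection{Changing the periods}

\begin{lemma}\label{change}
If two admissible tuples $\bn$ and $\bn'$ differ in only one entry, then $\CC(\bn)=\CC(\bn')$.
\end{lemma}

\begin{proof}
We may assume that they differ in the last entry. Let $\bn^-$ be the tuple of their first $m-1$ entries. Forgetting the last cycle gives open maps from $X_\bn$ and $X_{\bn'}$ to the irreducible variety $X_{\bn^-}$. So the images of $\La_\bn^{-1}(W_\bn)$ and $\La_{\bn'}^{-1}(W_{\bn'})$ contain a common non-empty Zariski open set.

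The map $\La_{\bn^-}$ is dominant, and $\mathbb S^{m-1}$ is Zariski dense in $\C^{m-1}$. Hence this open set contains a point $x$ with $a^-:=\La_{\bn^-}(x)\in\mathbb S^{m-1}$. Let $f$ be the underlying map.

The point $x$ has a lift in $X_\bn$ that lies over some $(a^-,w)\in W_\bn$. The line $\{a^-\}\times\C$ lies in $W_\bn$ except for finitely many points. Move $(a^-,w)$ along this line, within $W_\bn$, to a point of $\mathbb S^m$, and lift the path. The lift projects into $\CC$, so $f\in\CC(\bn)$ by Lemma~\ref{same}. In the same way $f\in\CC(\bn')$.
\end{proof}

{\noindent\em Proof of Theorem \ref{core}.}
Take two maps in $\DD$, with tuples of periods $\bn$ and $\bn'$. By Lemma~\ref{same} they belong to $\CC(\bn)$ and $\CC(\bn')$.

Choose a tuple $\bn''$ of $m$ distinct integers larger than all entries of $\bn$ and $\bn'$. Replace the entries of $\bn$ by those of $\bn''$, one at a time. A generic map has cycles of every period, all with multiplier different from $1$, so each intermediate tuple is admissible. Lemma~\ref{change} gives $\CC(\bn)=\CC(\bn'')$. Likewise $\CC(\bn')=\CC(\bn'')$. \qed

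\appendix

\section{Loops in coordinate lines}

The following statement is of Zariski--van Kampen type.

\begin{lemma}\label{lines}
Let $W\subset\C^k$ be a non-empty Zariski open set and let $S\subset\C$ be infinite. There is $a\in W\cap S^k$ such that $\pi_1(W,a)$ is generated by loops each of which lies in a line parallel to a coordinate axis.
\end{lemma}

\begin{proof}
We use induction on $k$, the case $k=1$ being clear. The inclusion of a non-empty Zariski open subset into $W$ is surjective on fundamental groups, so we are free to shrink $W$. We may thus assume that $W=\{P\ne0\}$, where $P$ is a square-free polynomial of positive degree in the last variable.

Choose $a_k\in S$ with $P(\cdot,a_k)\not\equiv0$. Let $B\subset\C^{k-1}$ be the set on which $P(\cdot,a_k)$, and the leading coefficient and the discriminant of $P$ in the last variable, are all non-zero. Replace $W$ by $W\cap(B\times\C)$.

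The projection $W\to B$ is now a locally trivial fibration. Its fibers are punctured lines, and it has the section $x\mapsto(x,a_k)$. So, for every $a'\in B$, the group $\pi_1(W,(a',a_k))$ is generated by loops in the fiber over $a'$ and loops in $B\times\{a_k\}$. Choose $a'$ by applying the induction hypothesis to $B$.
\end{proof}

\section{Surgery with Blaschke products}

The next lemma is the classical surgery of Douady, Hubbard and McMullen (see \cite{Mc2}, and \cite{Mi4} for hyperbolic maps). We recall the argument, since we allow critical points in the Julia set.

\begin{lemma}\label{blaschke}
A geometrically finite map $f\in\CC$ without parabolic cycles is joined to a postcritically finite map by a path in $\CC$.
\end{lemma}

\begin{proof}
The Fatou components that meet a critical orbit are discs, and they form a finite forward invariant collection. Choose a center in each of them so that centers map to centers. In Riemann coordinates, $f$ is then represented on this collection by a system $B_0$ of Blaschke products vanishing at $0$. Multiplying all zeros by $1-t$ gives a path of systems $B_t$, $0\le t\le1$, that ends at a system of monomials.

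Each cycle contains a product of degree at least two. By the Schwarz lemma we can therefore choose a union $V$ of round discs, one in each copy of $\D$, such that for all $t$ the set $V$ contains the critical values of $B_t$ and $B_t(\overline V)\subset V$. Put $V_t=B_t^{-1}(V)$. It consists of one Jordan disc in each copy of $\D$.

Suppose that $B_s$ is realized by a rational map, and let $t$ be close to $s$. Modify this map so that it equals $B_t$ on $V_t$ and is unchanged outside a small neighborhood $V'$ of $\overline{V_s}$. On $V'\smm V_t$ interpolate by a $C^1$-small perturbation, continuously in $t$, with no change for $t=s$. The image of $V'$ lies in $V_t$, and $V_t$ is forward invariant. So every orbit meets $V'\smm V_t$ at most once.

Straightening gives a path of rational maps. Their Julia sets are homeomorphic to $J(f)$, and their critical orbits in the Julia set are finite. The map at time $t$ is conformally conjugate to $B_t$ on $V_t$. Since there are no critical values outside $V$, this conjugacy extends by successive lifts to the whole Fatou components. So $B_t$ is realized.

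The allowed size of $|t-s|$ depends only on the path of Blaschke products, and by compactness it is bounded below. After finitely many steps we realize $B_1$. Then every critical point of the Fatou set is a center, so the map is postcritically finite.
\end{proof}

\end{document}
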